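\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pop}{\mathsf{pop}}
\newcommand{\Rub}{\textsc{Rubber}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\hG}{\widehat G}

\begin{document}
\title{Polynomial-Size Short-Circuit Resilient Circuits\\ Beyond the $1/5$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A short-circuited gate outputs one of its inputs, chosen by an adversary.
Braverman, Efremenko, Gelles and Yitayew showed that every formula has a polynomial-size version that withstands a $1/5-\eps$ fraction of such gates on each path, and that formulas can do no better.
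For general circuits, the best known conversion has quasi-polynomial size and withstands a $1/51$ fraction.
We efficiently convert \emph{any circuit} into a \emph{polynomial-size} circuit of constant fan-in that withstands a $1/4-\eps$ fraction. We also show that subexponential size does not allow any constant above $1/3$.

\medskip
Our construction is an interactive coding scheme whose parties know the locations of the faults in advance and steer around them. Some such feature is needed: without it, monotone circuits must suffer a superpolynomial blowup.
\end{abstract}

\section{Introduction}

Can a circuit of AND and OR gates keep working when some of its gates merely forward one of their inputs? Kleitman, Leighton and Ma~\cite{KLM97} introduced this \emph{short-circuit} noise and treated a bounded total number of faults. Kalai, Lewko and Rao~\cite{KLR12} allowed the adversary a constant fraction of the gates on \emph{every} input-to-output path. They converted any formula into a polynomial-size formula resilient to a fraction of $\frac16-\eps$. Braverman, Efremenko, Gelles and Yitayew~\cite{BEGY19} raised the fraction to $\frac15-\eps$, using gates of fan-in $O_\eps(1)$. They also proved that $\frac15$ cannot be reached by formulas of subexponential size whose leaves all have the same depth.

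General circuits have turned out to be harder. Efremenko et al.~\cite{EHK22} converted any circuit of size~$s$ into one of size $s^{O(\log s)}$ that is resilient to a fraction of $\frac1{51}$. Kalai and Saxena~\cite{KS25} obtained polynomial size and some constant fraction for circuits of polylogarithmic depth. To our knowledge, polynomial size for all circuits has remained open for every positive fraction.

We obtain polynomial size for all circuits, with a fraction that exceeds the optimum for formulas. Call a circuit \emph{layered} if all its input-to-output paths have the same length.

\begin{theorem}[Main]\label{thm:main}
For any $\eps>0$, any circuit $C$ can be converted in time $\poly_\eps(|C|)$ into a layered circuit $C'$ of fan-in $O_\eps(1)$ and size $\poly_\eps(|C|)$ that computes the same function as $C$, even when up to $\frac14-\eps$ of the gates on every input-to-output path are short-circuited.

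The same holds with fan-in $3$ for the fraction $\frac15-\eps$, and with fan-in $2$ for the fraction $\frac17-\eps$. If $C$ is monotone, so is $C'$.
\end{theorem}

The circuit $C'$ reuses intermediate values even when $C$ is a formula. By the converse in~\cite{BEGY19}, this is unavoidable above $\frac15$. Reusing values does not make arbitrary fractions possible.

\begin{theorem}[Converse, informal]\label{thm:conv-inf}
A circuit for the parity of $v$ bits that is resilient to a fraction above $\frac13$ has size at least $2^{v-1}$, whatever its depth and fan-in.
\end{theorem}

The optimal fraction for polynomial-size layered circuits therefore lies in $[\frac14,\frac13]$. We do not determine it. We also make no attempt to optimize the degree of the polynomial, which is $\poly(1/\eps)$.

Like the works above, we use the Karchmer--Wigderson correspondence~\cite{KW90}. Alice controls the AND gates, Bob controls the OR gates, and a fault overrides a party's move. It is customary to look for strategies that work against all noise patterns at once. For formulas this loses nothing~\cite{BEGY19}, but Haeupler and Resch~\cite{HR18} observed that a resilient circuit need not yield such a protocol. Our strategies depend on the noise pattern, and the next theorem explains why. Call a circuit \emph{strongly resilient} if the formula obtained by unfolding it is resilient. Pattern-independent strategies always give strong resilience.

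\begin{theorem}[Informal]\label{thm:strong-inf}
Some function of $v$ bits has monotone circuits of polynomial size, yet every monotone circuit for it that is strongly resilient to a constant fraction has size $v^{\Omega(\log v/\log\log v)}$.
\end{theorem}

\subsection{Technique overview}

\paragraph{Achievability: Coding with foresight.}
Fix a noise pattern with at most $e$ faults per path, and label each node with the largest number of faults on a path leaving it. The labels never increase along a wire, and they drop at every faulty gate. Thus a faulty gate lowers the budget available further down, \emph{even if the execution never visits that gate}, provided that it has a path to the node where the execution continues.

Bob uses this to avoid the noise altogether. Each of his moves can be made in any one of a long chain of blocks of gates, and each of his messages says where the next one will be sent. He skips the blocks that are too noisy. A path runs through all the skipped blocks, so the total delay is about $e$. His first message has to be protected by repetition, which costs another $e$.

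Alice cannot do the same, because Bob's choice of a block has to be made separately for each thing she might say in between. She therefore sends only one of three symbols per turn, and maintains a stack in which she can erase errors. This costs $2e$ gates, for a total depth of about $4e$.

The obstacle to polynomial size is that undoing a wrong step in $C$ requires remembering earlier gates of $C$. Our scheme remembers one gate and never undoes a single step; it can only restart. Instead, Alice announces beforehand how long the next step must be confirmed before it becomes final. If she asks for a long confirmation, then some path through that step contains many faults. A special \emph{hub} state connects this path to the state that is actually reached, so the time spent is charged to the adversary. The announcement is a table on a geometric grid and takes only $O(\log |C|)$ bits.

\paragraph{Converse: Impossibility bounds.}
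For Theorem~\ref{thm:conv-inf} we make the bottom third of the circuit faulty. As in~\cite{BEGY19}, we then use the fact that one party speaks at most half of the time in the remaining part. For Theorem~\ref{thm:strong-inf} we show that a small strongly resilient circuit yields a short Karchmer--Wigderson protocol. Resilience lets the parties jump to nearby nodes, so they only need to discuss a small set of landmarks.

\subsection{Other related work}
Erasing errors with a special symbol is the rubber method of Ahlswede, Deppe and Lebedev~\cite{ADL06}. Rewinding of this kind underlies the interactive schemes with feedback in~\cite{KLR12,EGH16}. Senders who know the error positions appear in the theory of localized errors~\cite{BGP89}. Geometrically spaced checkpoints are used for small-memory interactive coding in~\cite{HR18}. We also use the majority vote of Boyer and Moore~\cite{BM91}, and our hierarchy of landmarks resembles that of Thorup and Zwick~\cite{TZ05}. For formulas, \cite{EHK22} obtains resilient circuits of near-linear size, which we do not match.

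\subsection{Organization}
Section~\ref{sec:prelim} fixes the model, and Section~\ref{sec:imp} proves the two impossibility bounds. Section~\ref{sec:scheme} describes and analyzes the coding scheme as an abstract game. Section~\ref{sec:circuits} realizes the game by gates and proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notations}
Logarithms are binary and $[n]=\{1,\dots,n\}$. For a pair $p=(p_1,p_2)$ we write $|p|=p_1+p_2$. Order and minimum of pairs are coordinatewise.

\paragraph{Circuits}
A circuit is a rooted acyclic graph whose inner nodes are AND and OR gates and whose leaves are literals. Edges point from a gate to its inputs, called its \emph{children}, and every node is reachable from the root. The size $|C|$ is the number of nodes. The depth is the largest number of gates on a path. A circuit is monotone if no leaf is negated.

\paragraph{Short-Circuit Noise}
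A \emph{noise pattern} selects some \emph{faulty} gates and one child for each. A faulty gate takes the value of its selected child.

\begin{definition}
A circuit is \emph{$e$-resilient} if, on every input, its output is unchanged by every noise pattern with at most $e$ faulty gates on each root-to-leaf path. It is \emph{strongly $e$-resilient} if the formula obtained by unfolding it is $e$-resilient.
\end{definition}

Subdividing an edge by a gate with a single child preserves both properties. So an $e$-resilient circuit of depth $n$ can be made layered, with polynomial blowup, and it then tolerates a fraction $e/n$ on every path.

\paragraph{Games}
A strategy for Alice picks the next child whenever a walk from the root stands at a non-faulty AND gate. All other steps are adversarial. A strategy for Bob does the same at non-faulty OR gates. Strategies may depend on the input, the walk so far, and the noise pattern. The following is the one-sided view of noise from~\cite{KLR12}.

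\begin{lemma}\label{lem:game}
Fix an input and a noise pattern. If Alice can force the walk to end at a false literal, the output is $0$. If Bob can force it to end at a true literal, the output is $1$.
\end{lemma}
\begin{proof}
A non-faulty AND gate of value $1$ has only children of value $1$, and any other gate of value $1$ has at least one. So if the output is $1$, the adversary can stay on nodes of value $1$ against any strategy of Alice. The second statement is dual.
\end{proof}

If one strategy of Alice wins against all patterns with at most $e$ faults per path, it wins against every walk that overrides it at most $e$ times, since those overrides form such a pattern. The same is true for Bob. This is why pattern-independent strategies give strong resilience.

In the Karchmer--Wigderson game for $f$, Alice holds $x\in f^{-1}(0)$, Bob holds $y\in f^{-1}(1)$, and they seek a literal that is false on $x$ and true on $y$. A protocol with $c$ bits gives a formula for $f$ of fan-in $2$ and depth $c$, which is monotone if the protocol only outputs unnegated literals~\cite{KW90}.

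\section{Impossibility Bounds}\label{sec:imp}

\subsection{Resilience above $1/3$}

\begin{theorem}\label{thm:conv}
If $f$ has an $e$-resilient circuit $C$ of depth $n\le 3e$, then $f$ has a DNF with at most $|C|$ terms or a CNF with at most $|C|$ clauses. If $f$ is the parity of $v$ bits, then $|C|\ge2^{v-1}$.
\end{theorem}
\begin{proof}
Call a node $w$ \emph{low} if every path from it has at most $e$ gates, and let $L(w)$ be the set of literals below it. Any noise pattern on the low gates is allowed. Fix $x\in f^{-1}(0)$ and $y\in f^{-1}(1)$. On $x$, short-circuit the low gates towards true leaves wherever possible. On $y$, do the same towards false leaves. The root still has the values $0$ and $1$, respectively.

A non-faulty gate with these two values has a child with the same two values. Following such children, we reach a low node $w$ after at most $n-e\le2e$ gates. All literals in $L(w)$ are false on $x$ and true on $y$.

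Suppose that the path to $w$ has at most $e$ AND gates. Short-circuiting them along the path makes the output $1$ whenever $w$ has value $1$. Hence $\bigwedge L(w)$ implies $f$, and this term accepts $y$. Otherwise the path has at most $e$ OR gates. Then, dually, $f$ implies $\bigvee L(w)$, and this clause rejects $x$.

So either every $y$ is accepted by such a term, or some $y$ is not, in which case every $x$ is rejected by such a clause. Finally, a DNF or CNF for parity needs $2^{v-1}$ terms or clauses.
\end{proof}

\subsection{Strong resilience at polynomial size}

\begin{theorem}\label{thm:strong}
Fix $\delta>0$. If $f$ has a layered circuit $C$ of size $S$ and depth $n$ that is strongly $\lfloor\delta n\rfloor$-resilient, then $f$ has a formula of fan-in $2$ and depth $2^{O_\delta(\sqrt{\log S\log\log S})}$. The formula is monotone if $C$ is.
\end{theorem}
\begin{proof}
Fix $x\in f^{-1}(0)$ and $y\in f^{-1}(1)$. For a node $w$, let $R_x(w)$ be the least number of faults per path that makes the unfolded formula at $w$ output $1$ on $x$. Define $R_y(w)$ likewise for the output $0$ on $y$. Put $R=\min(R_x,R_y,n+1)$. Then $R>\delta n$ at the root, and any leaf with $R>0$ solves the Karchmer--Wigderson game.

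Along an edge, $R$ drops by at most $1$. At an AND gate, $R_y$ does not drop at any child. Also, $R_x$ does not drop at some child, as patterns on disjoint subformulas can be combined. OR gates are dual. Thus with $O(\log S)$ bits the parties can take one step without decreasing $R$.

Fix an integer $K$, and let $\eta=\delta/K$ and $\tau=S^{1/K}$. The \emph{ball} of radius $r$ at $w$ is the set of nodes at most $r$ steps below $w$. For $j=0,\dots,K$ we solve the following task with $c_j$ bits. Given $w$, and $r$ at most the distance from $w$ to the leaves, such that this ball has at most $\tau^j$ nodes, find a node $r$ steps below $w$ with $R\ge R(w)-j\eta r$. For $j=0$ we have $r=0$ and $c_0=0$.

Let $j\ge1$. For $u$ in the ball, let $r(u)\le r-\dist(w,u)$ be the least radius at which the ball at $u$ has more than $\tau^{j-1}$ nodes, if there is one. Each of these smaller balls contains more than a $1/\tau$ fraction of the large one. Hence some set $Q$ of $O(\tau\log S)$ nodes of the large ball contains $w$ and meets them all. The parties exchange their values on $Q$ and move to the $w^*\in Q$ that maximizes $R(\cdot)+j\eta\dist(w,\cdot)$.

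They then iterate as follows. From the current node $u$ they advance $r(u)-1$ steps by task $j-1$, and take one more step without loss. If $r(u)$ is undefined, they finish by task $j-1$. At distance $t$ from $w^*$ we have $R(u)\ge R(w^*)-(j-1)\eta t$, so the final node is as required. Moreover, $Q$ has a node in the ball of radius $r(u)$ at $u$, where $R\ge R(u)-r(u)$. The choice of $w^*$ therefore forces $r(u)\ge\eta t$. So there are $O(\eta^{-1}\log S)$ iterations, and
\[
c_j\le O(\tau\log^2S)+O(\eta^{-1}\log S)\,(c_{j-1}+\log S).
\]
Task $K$ at the root, with $r=n$, solves the game using $S^{1/K}\cdot O_\delta(K\log S)^{K+2}$ bits. Take $K=\lceil\sqrt{\log S/\log\log S}\,\rceil$.
\end{proof}

Raz and McKenzie~\cite{RM99} gave functions of $v$ bits that have polynomial-size monotone circuits and require monotone depth $v^{\Omega(1)}$ at fan-in $2$. For these, Theorem~\ref{thm:strong} gives $\log S\log\log S=\Omega(\log^2v)$, which proves Theorem~\ref{thm:strong-inf}.

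\section{A Coding Scheme with Foresight}\label{sec:scheme}

Let $C$ have size $s$. We may assume that its root is a gate and that each gate has two children, numbered $0$ and $1$. Fix an integer $q\ge100$. From now on, $O(\cdot)$ hides absolute constants and $O_q(\cdot)$ hides constants that depend on $q$. Set
\begin{gather*}
Z=q^2,\qquad \gamma=2/q,\qquad m=(2q+1)^3\lceil\log 8N\rceil,\qquad B=qm+4q^2,\\
H=N/q^2,\qquad I=(1+25/q)N,\qquad J=(1+12/q)N,
\end{gather*}
where $N$ is the least positive multiple of $q^2$ with $N\ge2q^2sB$. Then $N=O_q(s\log s)$ and $H\ge m+1$. The number $N$ will be the noise budget, measured in units of $O_q(\log s)$ gates.

\subsection{The coding scheme}

\paragraph{States}
A state consists of:
\begin{itemize}[nosep]
\item counters $P=(i,j)$, where $i$ is Alice's \emph{level} and $j\le J$ is Bob's \emph{delay};
\item a node $g$ of $C$, and two \emph{anchors} $p\le p'\le P$;
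\item a stack of bits, of which we record only the height $h$, the \emph{header} (positions $1,\dots,m$) and the \emph{payload} (positions $H+1,\dots,H+m+1$);
\item a flag that says whether the state is in the \emph{hub}.
\end{itemize}
We will always have $i\le I+q+Z\le2N$, so $|P|\le4N$. For $t\in\{0,N/q,2N/q,\dots,N\}$, the initial state $\sigma^{(t)}$ has $P=p=p'=(0,t)$, has $g$ at the root and an empty stack, and is not in the hub. A state with $i\ge I$ in which $g$ is a leaf is \emph{terminal}, and its output is $g$. We only consider states reachable from an initial state.

\paragraph{Cells}
Given a state, let $\rho=|P|-|p|$, and let $\lambda$ be the largest power of two that is at most $\max(1,\rho/q)$. The \emph{cell} of the state is $(\lambda,\alpha,\beta,\nu)$, where
\[
\alpha=\lceil (i-p_1)/\lambda\rceil,\qquad \beta=\lceil (j-p_2)/\lambda\rceil,\qquad \nu=\lceil(|p'|-|p|)/\lambda\rceil .
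\]
As $\rho<2q\lambda$ and $\lambda\le4N/q$, there are at most $m$ cells. We read a string of $m$ bits as a \emph{table} indexed by cells. The cell and $p$ determine the numbers
\[
i^+=p_1+\alpha\lambda,\qquad i^-=i^+-\lambda,\qquad j^+=\min(J,\,p_2+\beta\lambda).
\]
They satisfy $i^-<i\le i^+$ and $j\le j^+\le j+\rho/q$.

\begin{definition}
Consider a state outside the hub with $i<I$. It is \emph{ripe} if $g$ is a gate, $h\ge H$, $i\ge p'_1+Z$, and the header has a $1$ at the state's cell. It is a \emph{landing} state if $h=H$ and $p'=P$.
\end{definition}

\paragraph{Transitions}
A non-terminal state has two kinds of transitions. A \emph{wait}, available if $j<J$, increases $j$ by one. A \emph{turn} is specified by a word from Bob and an outcome from Alice.
\begin{itemize}[nosep]
\item A \emph{word} is a tuple $(b,g^*,T^*,p^*)$ of a bit, a node of $C$, a table, and a pair in $\{0,\dots,2N\}^2$.
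\item An \emph{outcome} is either $(a,z)$ with $a\in\{0,1,\pop\}$ and $0\le z<Z$, or $(\bot,Z)$.
\end{itemize}
One should think of $a$ as the symbol received from Alice and of $z$ as an amount of noise that was detected while receiving it. Algorithm~1 defines a turn. A \emph{play} is a maximal sequence of transitions from an initial state.

\begin{framed}
\noindent\textbf{Algorithm 1: A turn with word $(b,g^*,T^*,p^*)$ and outcome $(a,z)$.}

\noindent Apply the first rule that fits. The conditions, and $j^+$, refer to the state before the turn.
\begin{enumerate}[itemsep=2pt]
\item \textbf{Closing turn} ($i\ge I$). Move $g$ to child $b$ if it is an OR gate. If it is an AND gate, move to child $a$, or to child $0$ when $a$ is not a bit.
\item \textbf{Hub turn} (the state is in the hub). Add $z$ to $i$. If $a\ne\bot$, leave the hub: set $g\gets g^*$, $p\gets\min(p^*,P)$, $p'\gets P$, and install a stack of height $H$ with header $T^*$.
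\item \textbf{Commit} (the state is ripe and $(a,z)\ne(\pop,0)$). Add $z$ to $i$.
 \begin{enumerate}[nosep]
 \item If $h\ge H+m+1$, the commit is \emph{full}. Move $g$ to child $b$ if it is an OR gate, and to the child named by the last payload bit otherwise. Copy the first $m$ payload bits to the header. Set, in this order, $h\gets H$, $j\gets j^+$, $p\gets p'$, $p'\gets P$.
 \item Otherwise enter the hub: empty the stack, move $g$ to the root, and set $p,p'\gets P$.
 \end{enumerate}
\item \textbf{Ordinary turn.} Add $z$ to $i$. If $a=\pop$ and $h>0$, pop one bit. Otherwise, if $a\ne\bot$, push $a$ (push $0$ if $a=\pop$) and add $q$ to $i$. If the stack is now empty, \emph{reset}: move $g$ to the root and set $p,p'\gets P$.
\end{enumerate}
\end{framed}

There are at most $\poly(N)\cdot 2^{2m}=s^{O_q(1)}$ states and words.

\subsection{Basic properties}

\begin{lemma}\label{lem:length}
Every play has $O(N/q)$ turns. For $r\in\{2,3\}$, the sum of $q+rz$ over its turns is at most $(r+O(1/q))N$.
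\end{lemma}
\begin{proof}
There are at most $s$ closing turns, and they contribute at most $sB\le N/q$. Over the other turns, $\sum z$ plus $q$ times the number of pushes is the final level, which is $(1+O(1/q))N$. Neither a full commit nor a passage through the hub increases the height, so there are no more pops than pushes.

Each remaining turn is a commit, an exit from the hub, or has $z=Z$. The number $p'_1$ never decreases, and each commit raises it by at least $Z$. Each exit from the hub is preceded by its own commit. So there are $O(N/q^2)$ remaining turns, and both bounds follow.
\end{proof}

In particular, the transitions form an acyclic graph. For $y$ with $C(y)=1$, Bob's \emph{honest word} has $g^*$ equal to the root and $p^*=(2N,2N)$. Its bit $b$ names a child of $g$ that is true on $y$, if there is one.

\begin{lemma}\label{lem:bob}
A turn with the honest word, and any outcome, preserves the property $g(y)=1$ and does not increase $j-(|p|+|p'|)/q$.
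\end{lemma}
\begin{proof}
The node $g$ only moves to the root or to a true child. A full commit raises $j$ by at most $\rho/q$ and raises $|p|+|p'|$ by at least $\rho$. Every other turn keeps $j$, and either keeps the anchors or moves both up to $P$.
\end{proof}

The next lemma is the purpose of the hub.

\begin{lemma}\label{lem:hub}
From a ripe state with counters $P$, every landing state with counters $P^*\ge P$ can be reached.
\end{lemma}
\begin{proof}
Play the outcome $(\pop,0)$ until $h=H$. The state is still ripe, so the outcome $(0,0)$ now enters the hub with counters $P$. Wait until $j=P_2^*$. Play $(\bot,Z)$ until $P^*_1-i<Z$. Then play $(0,P^*_1-i)$ with the word that describes the landing state.
\end{proof}

\subsection{Correctness: Alice's strategy}

A \emph{potential} is a function $G$ from states to $[0,N]$ that does not increase along any transition. Suppose that Alice declares an \emph{intended} symbol in $\{0,1,\pop\}$ before each turn. The turn is \emph{corrupted} if $a$ is neither that symbol nor $\bot$. A play \emph{obeys} $G$ if, for every turn,
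\begin{equation}\label{eq:obey}
G(\sigma')\le G(\sigma)-z-q\cdot\mathbf 1[\text{the turn is corrupted}].
\end{equation}
Here the turn is played from $\sigma$, and $\sigma'$ is the state from which the next turn is played, or the terminal state. Bob's words and waits are arbitrary.

\begin{proposition}\label{prop:alice}
For every $x$ with $C(x)=0$ and every potential $G$, Alice has a strategy such that every play that obeys $G$ outputs a literal that is false on $x$.
\end{proposition}

We first describe the strategy. Let $\hG(P)$ be the maximum of $G$ over the landing states with counters at least $P$, or $0$ if there are none. This function is nonincreasing in $P$. For an anchor $p$ and a number $\Lambda$, let $T(p,\Lambda)$ be the table that has a $1$ at the cell $(\lambda,\alpha,\beta,\nu)$ exactly when
\begin{equation}\label{eq:table}
\hG(i^+,j^+)+i^-\ \ge\ \Lambda+\gamma(2|p|+\nu\lambda)+q(H+m+1).
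\end{equation}

Alice privately keeps three numbers, initially $\kappa=0$, $\Lambda=N$ and $\Psi=|p|+|p'|$. She trusts the bottom $\kappa$ bits of the stack. Her \emph{script} is the following infinite string. Its header is $T(p,\Lambda)$. Its payload is $T(p',\Lambda+B)$, followed by the number of a child of $g$ that is false on $x$ (or $0$ if there is none). All its other bits are $0$. If $h>\kappa$ she intends $\pop$, and otherwise she intends bit $h+1$ of the script. She updates her numbers as follows, using the new values of $h,p,p'$.
\begin{itemize}[nosep]
\item After an ordinary turn that pushes her intended bit and is not corrupted, she increases $\kappa$ by one. After any other ordinary turn she sets $\kappa\gets\min(\kappa,h)$. After a reset she sets $\Psi\gets|p|+|p'|$.
\item A commit with $\kappa\ge m$ is \emph{good}. She then sets $\kappa\gets H$, $\Lambda\gets\Lambda+B$, $\Psi\gets|p|+|p'|$.
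\item After a commit with $0<\kappa<m$ she sets $\kappa\gets0$, $\Lambda\gets\Lambda+B$.
\end{itemize}
Nothing else changes these numbers. Once a commit that is not good has occurred, $\kappa$ stays $0$ until the next reset.

\begin{claim}\label{clm:inv}
In a play that obeys $G$, every state with $i<I$ from which a turn is played satisfies
\begin{equation}\label{eq:inv}
G+i-q\kappa\le\Lambda+\gamma\Psi .
\end{equation}
Furthermore, $\kappa\le h$. If $\kappa>0$, or if the stack is empty outside the hub, then $g(x)=0$, $\Psi=|p|+|p'|$, and the recorded bits in positions up to $\kappa$ agree with the script. Every good commit is full.
\end{claim}
\begin{proof}
We use induction on the turns. The claim holds at the start, and $\Psi$ never decreases and is at most $2|P|$.

In every turn, \eqref{eq:obey} pays for adding $z$ to $i$. An uncorrupted push adds $q$ to both $i$ and $q\kappa$, and an uncorrupted pop leaves $\kappa$ alone. A corrupted ordinary turn raises $i-q\kappa$ by at most a further $q$, which \eqref{eq:obey} also pays for. A commit that is not good loses $q\kappa<B$, and this is added to $\Lambda$ when $\kappa>0$. In all these cases the other assertions are immediate, since the script only changes at commits, hub exits and resets.

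It remains to treat a good commit, played from a ripe state $\sigma$. The header is $T(p,\Lambda)$, so \eqref{eq:table} holds at the cell of $\sigma$. Lemma~\ref{lem:hub} gives $G(\sigma)\ge\hG(i^+,j^+)$. As $i>i^-$ and $2|p|+\nu\lambda\ge\Psi$, inequality~\eqref{eq:inv} yields $\kappa\ge H+m+1$. Hence the commit is full and uses the payload of the script. The new node is false on $x$, and the new header agrees with the new script.

Write $G_\new,i_\new,\Psi_\new$ for the values when the next turn is played, and assume $i_\new<I$. We must prove
\begin{equation}\label{eq:goal}
G_\new+i_\new-qH\le\Lambda+B+\gamma\Psi_\new .
\end{equation}
Consider the part of the play since the last reset or commit, or since the start. Throughout it, $g,p,p',\Lambda,\Psi$ are constant. It begins at level $p'_1$ with $h\le H$, so it contains a push. Let $\sigma_0$ be the state from which its last turn with an outcome other than $(\pop,0)$ was played, not counting the present commit. Mark the data of $\sigma_0$ by the subscript $0$. Then $h_0\ge H+m$, the header has not changed since $\sigma_0$, and
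\begin{equation}\label{eq:inew}
i_\new\le i_0+q+2Z .
\end{equation}
The turn from $\sigma_0$ was not a commit, so $\sigma_0$ is not ripe. This leaves two cases.

\smallskip\noindent\emph{Case 1: $i_0<p'_1+Z$.} Apply \eqref{eq:inv} at the first turn of this part of the play, where $i=p_1'$ and $\kappa\le H$. It gives $G_\new\le\Lambda+\gamma\Psi-p'_1+qH$. By \eqref{eq:inew}, $i_\new\le p'_1+q+3Z\le p_1'+B$. So \eqref{eq:goal} holds.

\smallskip\noindent\emph{Case 2: \eqref{eq:table} fails at the cell of $\sigma_0$.} Since $\rho\ge\rho_0$, the number $\lambda_0$ divides $\lambda$. Therefore $i^+\ge i_0^+$, $j^+\ge j_0^+$ and $\nu\lambda\ge\nu_0\lambda_0$. As \eqref{eq:table} holds for $\sigma$ and fails for $\sigma_0$, we must have $i^->i_0^-$. These two numbers are congruent modulo $\lambda_0$, so $i^-\ge i_0^+$.

The commit thus produces a landing state with counters at least $(i_0^+,j_0^+)$, and $G_\new\le\hG(i_0^+,j_0^+)$. Combine the failure of \eqref{eq:table} with \eqref{eq:inew}, with $i_0\le i_0^-+\lambda_0$, and with $2|p|+\nu_0\lambda_0\le\Psi+\lambda_0$. This gives
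\[
G_\new+i_\new-qH\le\Lambda+\gamma\Psi+(1+\gamma)\lambda_0+q(m+2)+2Z .
\]
Finally, $(1+\gamma)\lambda_0\le2\lambda_0\le2+\gamma\rho_0$, while $\Psi_\new\ge\Psi+\rho_0$ and $q(m+2)+2Z+2\le B$. So \eqref{eq:goal} holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alice}]
Cut the play into periods at the resets. In one period $\Lambda$ grows at most $s$ times, since good commits move $g$ down $C$ and any other commit leaves $\kappa=0$ for the rest of the period. A period with a commit contains $H$ pushes, which raise the level by $N/q$. So there are at most $2q$ such periods, and
\[
\Lambda\le N+2qsB\le N+N/q,\qquad \gamma\Psi\le 8\gamma N=16N/q .
\]
Let $I_0=(1+24/q)N$, and consider a turn played at a level $I_0\le i<I$. Since $G\ge0$, \eqref{eq:inv} gives $q\kappa\ge7N/q$, so $h\ge\kappa\ge H$. Hence the state is outside the hub, $g(x)=0$, and the header is $T(p,\Lambda)$. The turn is not a reset, and if it is a commit then it is good.

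The left side of \eqref{eq:table} is at least $i-\lambda\ge N+20N/q$. The right side is at most
\[
N+N/q+\gamma(8N+\lambda)+2qH\le N+20N/q .
\]
So, as long as $g$ is a gate, the state is ripe whenever $i\ge p'_1+Z$. The next commit is then completed before the level grows by more than $q+3Z\le B$.

The play first reaches a level of at least $I_0$ at a level of at most $I_0+B$. Fewer than $s$ commits bring $g$ to a leaf, and this happens by level $I_0+sB<I$. That leaf is false on $x$. There is no further commit or reset, so it is the output.
\end{proof}

\section{From the Coding Scheme to Circuits}\label{sec:circuits}

Let $M=O_q(\log s)$ be the least number of bits that suffices to encode a word together with $3Z+1$ numbers in $\{0,\dots,J\}$, one for each outcome. Put
\[
u=qM,\qquad e=Nu,\qquad k=2(3q)^{3Z+1}.
\]
We build three $e$-resilient circuits, which differ only in their gadgets. Each has two parameters $r_A,r_B$, and its depth will be about $(1+r_A+r_B)e$.
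\[
\begin{array}{c|ccc}
\text{fan-in}&k+2&3&2\\\hline
(r_A,r_B)&(2,1)&(2,2)&(3,3)
\end{array}
\]

\subsection{Gadgets}
A gadget is an acyclic network of gates with outgoing edges that lead to labeled \emph{exits}. In the fan-in $2$ version, every gate with three children described below is replaced by two binary gates.

\paragraph{Alice's vote}
This gadget consists of AND gates. A gate records a \emph{lead} and a number $c$ of cancellations, both initially $0$, and a candidate symbol when the lead is positive. At lead $0$ the gate has three children, which choose a candidate in $\{0,1,\pop\}$ and set the lead to $1$. At a positive lead it has two. \emph{Agreeing} adds one to the lead. \emph{Disagreeing} subtracts one from the lead and adds one to $c$.

When the lead reaches $qu$, the gadget exits with the outcome $(a,\lfloor c/u\rfloor)$, where $a$ is the candidate. When $c$ reaches $Zu$, it exits with $(\bot,Z)$. Every outcome is reached by some path.

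\begin{lemma}\label{lem:vote}
A path with outcome $(a,z)$ has at most $u(q+r_Az+4)$ gates. If Alice always votes for $a^*$, the path has at least $uz$ faulty gates, and at least $u(z+q)$ if $a\notin\{a^*,\bot\}$.
\end{lemma}
\begin{proof}
The number of votes is the final lead plus $2c$, and $c<(z+1)u$. At most $c+1$ of them are cast at lead $0$. Pair each disagreement with the vote that it cancels. One vote of each pair differs from Alice's. If the final candidate is not $a^*$, so do all the uncancelled votes.
\end{proof}

\paragraph{Bob's rubber}
The gadget $\Rub(d,\ell)$, for $\ell\ge2$, consists of OR gates. A gate records a number $\pi$ of pushes, a number $c$ of pops, and the bottom $\ell$ bits of a stack of height $\pi-c$. It may pop if the stack is nonempty. It may push either bit if the height is below $\ell$, and a blank otherwise. The gadget exits with the $\ell$ recorded bits when $\pi=d+\ell$, and it \emph{gives up} when $c=d+1$.

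\begin{lemma}\label{lem:rubber}
\begin{enumerate}[label=(\alph*),nosep]
\item A path with $c$ pops has at most $d+\ell+c$ gates, or $d+2\ell+2c$ gates with fan-in $2$.
\item From the start of any move, the give-up exit can be reached.
\item For every $\ell$-bit string, Bob has a strategy under which at least $c$ moves have been overridden at any time. If at most $d$ moves are overridden, he never attempts to give up and the gadget exits with that string.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), at most $\ell+c$ pushes occur below height $\ell$, and only these need a second binary gate. For (b), push until $\pi\ge d+1$ and then pop.

For (c), let $\kappa$ be the length of the longest prefix of the stack that agrees with the string followed by blanks. Bob pops if the height exceeds $\kappa$, and pushes the next symbol otherwise. His own moves do not increase $\pi-\kappa$, and an overridden move increases it by at most one. So the number of overrides is at least $\pi-\kappa\ge c$, and the last inequality is strict when he wishes to pop. With at most $d$ overrides, the gadget ends with $\kappa\ge\ell$.
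\end{proof}

\paragraph{Bob's blocks}
A block is a gadget of OR gates with at most $(3q)^M$ designated \emph{entries}. A \emph{destination} is a pair of a number in $\{0,\dots,J\}$ and an entry. A \emph{message} is a word together with one destination for each outcome. A block has an exit for every message, and a \emph{skip} exit.

\begin{lemma}\label{lem:block}
For each of the three fan-ins there is a block of size $s^{O_q(1)}$ with the following properties.
\begin{enumerate}[label=(B\arabic*),nosep]
\item Every path has at most $(r_B+O(1/q))u$ gates.
\item Every exit can be reached from every entry.
\item For any set of faulty gates, at least one of the following holds. The block is \emph{usable}: for every message there is an entry from which Bob can force the exit of that message. Or it is \emph{noisy}: some path from an entry to the skip exit has at least $u-M$ faulty gates.
\end{enumerate}
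\end{lemma}
\begin{proof}
For fan-in $2$ or $3$, take $\Rub(u,M)$. It has a single entry, so a message fits in $M$ bits, and giving up serves as the skip exit. (Here and below, unused strings are read as some fixed message.) Properties (B1) and (B2) follow from Lemma~\ref{lem:rubber}. If Bob's strategy can fail for some message, a failing path has at least $u+1$ overridden moves. Delete its last move and continue to the give-up exit. This proves (B3).

For fan-in $k+2$, the entries correspond to the $M$-element subsets of $[u]$, which we call schedules. There are $\binom{qM}{M}\le(3q)^M$ of them. So there are at most $k^M$ messages, and we encode them as strings in $[k]^M$.

The gates are the triples $(w,t,S)$. Here $w$ is a string over $[k]$ of length less than $M$, $t\in[u]$ is the current \emph{slot}, and $S$ is a set of $M-1-|w|$ later slots. The entries are the gates in which $w$ is empty. With the convention $\min\emptyset=u+1$, the gate $(w,t,S)$ has the following edges.
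\begin{itemize}[nosep]
\item \emph{Send} $a\in[k]$: go to $(wa,\min S,S\setminus\{\min S\})$, or exit with the message $wa$ if $S=\emptyset$.
\item \emph{Pass}: go to $(w,t+1,S)$, if $t+1<\min S$.
\item \emph{Skip}: take the skip exit.
\end{itemize}
There are at most $k^Mu2^u$ gates, and (B1) and (B2) are clear.

For (B3), fix a message $\mu_1\cdots\mu_M$ and choose its schedule backwards. Put $t_{M+1}=u+1$. For $\ell=M,\dots,1$, let $t_\ell$ be the largest $t$ with $\ell\le t<t_{\ell+1}$ such that the gate
\[
(\mu_1\cdots\mu_{\ell-1},\ t,\ \{t_{\ell+1},\dots,t_M\})
\]
is not faulty. If all the $t_\ell$ exist, Bob can send the message from the entry $\{t_1,\dots,t_M\}$ without meeting a fault.

Suppose that $t_\ell$ does not exist. Start at the entry $\{1,\dots,\ell,t_{\ell+1},\dots,t_M\}$. Pass whenever possible, and otherwise send the next symbol of the message, except that at slot $u$ we skip. This path visits all $u$ slots. By the maximality of the chosen slots, its gates are faulty everywhere except possibly at $1,\dots,\ell-1$ and $t_{\ell+1},\dots,t_M$. So the block is noisy.
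\end{proof}

\subsection{The circuit}
Every non-terminal state $\sigma$ gets its own block, and every terminal state is a leaf labeled with its output. To \emph{route to $\sigma$ by a destination} means to apply the stated number of waits to $\sigma$ (stopping if $j=J$) and to connect to the stated entry of the resulting block. If $\sigma$ is terminal, it means to connect to its leaf. The wiring is as follows.
\begin{enumerate}
\item Each message exit of the block of $\sigma$ leads to its own copy of Alice's vote. Each outcome of that vote, with the word in the message, specifies a turn from $\sigma$. We route to the resulting state by the destination that the message assigns to this outcome.
\item Let $\sigma^+$ be $\sigma$ after one wait. The skip exit leads to the entries of the block of $\sigma^+$. If there is more than one entry, it does so through a tree of OR gates of fan-in $k$ and depth at most $M$. If $j=J$, the skip edges are deleted.
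\item The root is the first gate of the \emph{opening}, a copy of $\Rub(e,\ell_0)$ without its give-up edges. Its string encodes a destination for each of the $q+1$ initial states, so $\ell_0=O(qM\log q)=O(e/q)$. If it ends after $c$ pops, let $t=\lfloor qc/e\rfloor N/q$, and route to $\sigma^{(t)}$ by the corresponding destination. Note that $ut\le c<ut+e/q$.
\end{enumerate}
Let $C'$ be the part that is reachable from the root. It includes every entry of every block. Each root-to-leaf path of $C'$ traces a play.

Fix a noise pattern with at most $e$ faulty gates on each path.

\begin{proposition}\label{prop:zero}
If $C(x)=0$, then the noisy $C'$ outputs $0$ on $x$.
\end{proposition}
\begin{proof}
Let $uG(\sigma)$ be the largest number of faulty AND gates on a path that starts at an entry of the block of $\sigma$, and let $G=0$ on terminal states. Blocks have no AND gates, so by (B2) every entry attains this maximum. Each transition is realized by a path from one block to an entry of the next, or to a leaf. Hence $G$ is a potential, with values at most $e/u=N$.

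Alice runs the strategy of Proposition~\ref{prop:alice}, and in each vote she votes for her intended symbol. Consider a turn from $\sigma$, and let $\sigma'$ be as in~\eqref{eq:obey}. The walk goes from an entry of $\sigma$, through the vote, to an entry of $\sigma'$ or to its leaf. So $uG(\sigma)$ is at least $uG(\sigma')$ plus the number of faults met in the vote. By Lemma~\ref{lem:vote}, the play obeys $G$. It therefore ends at a false literal, and Lemma~\ref{lem:game} applies.
\end{proof}

\begin{proposition}\label{prop:one}
If $C(y)=1$, then the noisy $C'$ outputs $1$ on $y$.
\end{proposition}
\begin{proof}
Let $\Gamma(\sigma)$ be the largest number of faulty gates on a path that starts at an entry of $\sigma$, and let $\Gamma=0$ on terminal states. It does not increase along transitions. Call $\sigma$ \emph{sound} if $g(y)=1$ and
\[
\Gamma(\sigma)+(u-M)\Bigl(j-1-\frac{|p|+|p'|}{q}\Bigr)\le e .
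\]
A sound state has $j\le1+8N/q+N/(1-1/q)<J$.

We claim that every sound state $\sigma$ has a destination that routes to a node of value $1$. We use induction in reverse topological order, and the claim is clear for terminal states. If the block of $\sigma$ is noisy, then $\Gamma(\sigma)\ge u-M+\Gamma(\sigma^+)$. So $\sigma^+$ is sound, and we add one wait to its destination.

Otherwise the block is usable. By Lemma~\ref{lem:bob}, the honest word leads to a sound state for every outcome. Consider the message made of this word and the destinations given by the induction hypothesis. All exits of its vote have value $1$, so the vote has value $1$ whatever its faults are. From some entry Bob can force this message, and that entry has value $1$. The claim follows.

In the opening, Bob sends the following string by Lemma~\ref{lem:rubber}. If $(\sigma^{(t)})^+$ is sound, the destination for $\sigma^{(t)}$ is the one given by the claim, with one more wait. If not, it is any entry with no waits. At most $e$ of his moves are overridden, so this string is delivered. Let $t$ be the value at which the opening ends. The walk has then met at least $c\ge ut$ faults.

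Suppose that $(\sigma^{(t)})^+$ is not sound. Its node $g$ is the root and its delay is $t+1$, so $\Gamma((\sigma^{(t)})^+)>e-ut$. By (B2), we can extend the walk through the skip exit of $\sigma^{(t)}$ to a path with more than $e$ faults, which is impossible. So the opening ends at a node of value $1$, and the output is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:zero} and~\ref{prop:one}, $C'$ computes the same function as $C$ and is $e$-resilient. Its leaves are literals of $C$. There are $s^{O_q(1)}$ states, and each contributes $s^{O_q(1)}$ explicitly described gates. The opening has $2^{\ell_0}\poly(e)=s^{O_q(1)}$ gates. So $C'$ can be constructed in time $s^{O_q(1)}$.

To bound the depth, consider a path that leaves the opening towards $\sigma^{(t)}$. It has three kinds of parts.
\begin{itemize}[nosep]
\item By Lemma~\ref{lem:rubber}(a), the opening has at most $e+r_Bc+O(e/q)\le e+r_But+O(e/q)$ gates.
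\item At most $J-t$ blocks are left through the skip exit. By (B1), they and the trees that follow them have at most $(r_B+O(1/q))u(J-t)$ gates.
\item Each turn uses one block and one vote, with $u(q+r_Az+O(1))$ gates. By Lemma~\ref{lem:length}, the turns use at most $(r_A+O(1/q))e$ gates in total.
\end{itemize}
Since $uJ=(1+12/q)e$, the depth is $n\le(1+r_A+r_B+O(1/q))e$. The leading constant is $4$, $5$ or $7$, for fan-in $k+2$, $3$ or $2$, respectively. Make $C'$ layered as in Section~\ref{sec:prelim}, and take $q$ to be a sufficiently large constant times $1/\eps$. Then $e/n$ is at least $\frac14-\eps$, $\frac15-\eps$ or $\frac17-\eps$, respectively.
\end{proof}

\begin{thebibliography}{BEGY19}\small
\bibitem[ADL06]{ADL06} R.~Ahlswede, C.~Deppe and V.~Lebedev. Non-binary error correcting codes with noiseless feedback, localized errors, or both. In \emph{ISIT}, 2006.
\bibitem[BGP89]{BGP89} L.~A. Bassalygo, S.~I. Gelfand and M.~S. Pinsker. Coding for channels with localized errors. In \emph{4th Joint Swedish--Soviet Workshop on Information Theory}, 1989.
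\bibitem[BM91]{BM91} R.~S. Boyer and J~S. Moore. MJRTY: a fast majority vote algorithm. In \emph{Automated Reasoning: Essays in Honor of Woody Bledsoe}, 1991.
\bibitem[BEGY19]{BEGY19} M.~Braverman, K.~Efremenko, R.~Gelles and M.~A. Yitayew. Optimal short-circuit resilient formulas. In \emph{CCC}, 2019. arXiv:1807.05014.
\bibitem[EGH16]{EGH16} K.~Efremenko, R.~Gelles and B.~Haeupler. Maximal noise in interactive communication over erasure channels and channels with feedback. \emph{IEEE Trans. Inf. Theory} 62(8), 2016.
\bibitem[EHK$^+$22]{EHK22} K.~Efremenko, B.~Haeupler, Y.~T. Kalai, P.~Kamath, G.~Kol, N.~Resch and R.~R. Saxena. Circuits resilient to short-circuit errors. In \emph{STOC}, 2022. ECCC TR22-050.
\bibitem[HR18]{HR18} B.~Haeupler and N.~Resch. Coding for interactive communication with small memory and applications to robust circuits. arXiv:1805.06872, 2018.
\bibitem[KLR12]{KLR12} Y.~T. Kalai, A.~Lewko and A.~Rao. Formulas resilient to short-circuit errors. In \emph{FOCS}, 2012.
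\bibitem[KS25]{KS25} Y.~T. Kalai and R.~R. Saxena. Polynomial size, short-circuit resilient circuits for NC. In \emph{ITCS}, 2025. ECCC TR25-013.
\bibitem[KW90]{KW90} M.~Karchmer and A.~Wigderson. Monotone circuits for connectivity require super-logarithmic depth. \emph{SIAM J. Discrete Math.} 3(2), 1990.
\bibitem[KLM97]{KLM97} D.~Kleitman, T.~Leighton and Y.~Ma. On the design of reliable Boolean circuits that contain partially unreliable gates. \emph{J. Comput. Syst. Sci.} 55(3), 1997.
\bibitem[RM99]{RM99} R.~Raz and P.~McKenzie. Separation of the monotone NC hierarchy. \emph{Combinatorica} 19(3), 1999.
\bibitem[TZ05]{TZ05} M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{J. ACM} 52(1), 2005.
\end{thebibliography}
\end{document}
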